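\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\modm}{\mathcal{M}}
\newcommand{\mbar}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\co}{\mathcal{O}}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Lattice points in characteristic $p$]{Counting lattice points in the moduli space of curves in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H57; 14H10; 14G17; 11G32}

\begin{abstract}
\noindent Lattice points in the moduli space of curves are covers of the projective line branched over three points. We count these covers in a fixed characteristic $p\geq5$ as the degree tends to infinity. In every genus, the number of tame covers is asymptotically polynomial in the pole orders on each residue class modulo $p$. Hence the proportion of lattice points with good reduction at $p$ has a limit. We prove that this limit is less than 1 for each $p$ and tends to 1 as $p$ grows. The proof replaces Strebel differentials by quadratic differentials whose square root is fixed by the Cartier operator.
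\end{abstract}

\maketitle

\section{Introduction}
Let $f:X\to\bp^1$ be a connected genus $g$ cover, unramified outside $\{0,1,\infty\}$, with labeled poles $P_1,...,P_n$ of orders $b=(b_1,...,b_n)$. We say that $f$ has {\em type} $(g,b)$ if its ramification index is 2 at every point over 1 and at least 2 at every point over 0. Throughout, the degree $|b|=\sum b_i$ is even and
\[d=3g-3+n\geq1.\]
Norbury \cite{N1,N2} studied the number $N_{g,n}(b)$ of complex covers of type $(g,b)$, each weighted by $1/|{\rm Aut}|$. These covers are the lattice points of the cell decomposition of $\modm_{g,n}$. He proved that $N_{g,n}$ is a quasi-polynomial, computed by the Eynard-Orantin invariants of $xy-y^2=1$. Its top degree part is a multiple of Kontsevich's volume \cite{Ko}, namely
\begin{equation}\label{eq:vol}
V_{g,n}(b)=\frac{1}{2^{2d-g}\,d!}\int_{\mbar}\Psi^d,\qquad\Psi=\sum_{i=1}^nb_i^2\psi_i.
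\end{equation}

The same counting problem makes sense over $\overline{\mathbb F}_p$, where no Riemann existence theorem is available to turn it into combinatorics. Define $N^p_{g,n}(b)$ to be the weighted number of tamely ramified covers of type $(g,b)$ over $\overline{\mathbb F}_p$. Tame covers lift uniquely to characteristic zero, with the same ramification and automorphisms \cite[XIII]{SGA}. Thus $N^p_{g,n}(b)\leq N_{g,n}(b)$ counts the lattice points with good tame reduction at a chosen place over $p$. We determine its growth when $p$ is fixed.

\begin{theorem}\label{th:main}
Let $p\geq5$ and $r\in(\fp^\times)^n$. There is a homogeneous real polynomial $V^{p,r}_{g,n}$ of degree $2d$, unchanged when $r$ is multiplied by a scalar, such that
\[N^p_{g,n}(b)=V^{p,r}_{g,n}(b)+o(|b|^{2d})\quad\text{as }|b|\to\infty\text{ with }b\equiv r\bmod p.\]
\end{theorem}

Like (\ref{eq:vol}), this polynomial is an intersection number; see (\ref{eq:Vp}). If $p$ divides no $b_i$, the theorem shows that the density of good reduction
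\[\rho_p(b)=\lim_{t\to\infty,\ p\nmid t}\frac{N^p_{g,n}(tb)}{N_{g,n}(tb)}=\frac{V^{p,r}_{g,n}(b)}{V_{g,n}(b)},\qquad r=b\bmod p,\]
exists. For $n=1$ it depends only on $g$ and $p$.

\begin{theorem}\label{th:density}
For every $g$ and $b$,
\[\lim_{p\to\infty}\rho_p(b)=1.\]
On the other hand $\rho_p(b)\leq1-(2/5)^{d-1}/p$ for every $p\geq5$ dividing no $b_i$.
\end{theorem}

The order of the limits matters: the degree tends to infinity first. For example, fix any genus $g>0$ and then any sufficiently large prime $p$. For all large $m$ prime to $p$, at least 99\% of the leafless dessins of genus $g$ with one face and $m$ edges have good reduction at $p$, and a positive proportion do not.

A cover has good reduction when $p$ does not divide the order of its monodromy group \cite{SGA,Be}. Raynaud \cite{Ra} and Wewers \cite{We} treat groups of order divisible by $p$ exactly once, and Obus \cite{Ob} treats cyclic Sylow $p$-subgroups. We make no hypothesis on the group. Osserman \cite{Os} gives existence criteria in genus zero with one ramification point over each branch point. The closest earlier result is due to Zapponi \cite{Za}, who used $p$-adic theta functions to enumerate the Lam\'e curves with bad reduction. These are genus one covers akin to the case $(g,n)=(1,1)$. We know of no previous asymptotic count of this kind in arbitrary genus.

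Over $\mathbb C$ the differential $df^2/f(f-1)$ is, up to sign, a Strebel differential \cite{MP}. In characteristic $p$ we replace the Strebel condition by
\begin{equation}\label{eq:log}
\Car(q^{(p+1)/2})=F^*q,
\end{equation}
where $\Car$ is the Cartier operator and $F$ is Frobenius. We call solutions {\em logarithmic}, since (\ref{eq:log}) says that $\sqrt q$ is a logarithmic derivative. Strebel's existence and uniqueness theorem then takes the following form.

\begin{theorem}\label{th:strebel}
Let $r\in(\fp^\times)^n$. The logarithmic quadratic differentials on stable curves with leading term $r_i^2dz^2/z^2$ at $P_i$ form a finite flat cover $\mathcal Y_r\to\mbar$ of degree $p^d$.
\end{theorem}

This should be compared with Mochizuki's theorem on nilpotent indigenous bundles \cite{Mo}. Logarithmic forms are also central to \cite{Ra,We}, and moduli of exact forms are studied in \cite{Hi}.

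We realise almost all tame covers as the zeros of a section of a Prym variety over an open part of $\mathcal Y_r$. The derivative of this section is invertible and depends only on $b$ modulo $p$. This keeps most zeros away from the boundary, so that a N\'eron-Tate height counts them. For zeros and tangencies of sections over a base of dimension one see \cite{CDMZ,UU,UV}. We do not obtain a recursion for $V^{p,r}_{g,n}$, and when $d>1$ we prove that $\rho_p(b)$ is positive only for large $p$.

Section~\ref{sec:back} translates covers into quadratic differentials, and Section~\ref{sec:log} proves Theorem~\ref{th:strebel}. Theorem~\ref{th:main} is proven in Section~\ref{sec:zeros} and Theorem~\ref{th:density} in Section~\ref{sec:red}. In Section~\ref{sec:ex} we calculate $\rho_p$ in two cases.

\section{Background}\label{sec:back}

\subsection{Lattice point count.}
Call a cover of type $(g,b)$ {\em trivalent} if its indices over 0 are all 2 or 3. The other covers contribute $O(|b|^{2d-1})$ to $N_{g,n}(b)$, and hence, by lifting, to $N^p_{g,n}(b)$.

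To see this, recall that complex covers correspond to fatgraphs with integer edge lengths and boundary lengths $b$. A fatgraph which is not trivalent has at most $2d+n-1$ edges. The boundary lengths impose $n$ independent conditions unless the dual graph is bipartite. In that case they impose $n-1$, but then $n\geq2$ and all valencies are even. So there are at most $4g-4+2n\leq2d+n-2$ edges.

\subsection{Spectral curves.}
We work over a ring in which 6 and $r_1,...,r_n$ are invertible. Put $D=\sum P_i$. Let $\mathcal Q_r\to\mbar$ be the affine bundle, of rank $d$, of sections $q$ of $\omega_X(D)^2$ with leading coefficient $r_i^2$ at $P_i$.

If $X$ is smooth and $q$ has simple zeros, then $\eta^2=q$ defines a smooth double cover $\pi:\Sigma\to X$ of genus $g+d$, with involution $\iota$. The form $\eta$ has simple poles with residues $\pm r_i$ at the points $P_i^\pm$ over $P_i$. Its only zeros are double zeros at the ramification points. Adding a full level 3 structure on $\Sigma$ gives a finite \'etale cover of this open part of $\mathcal Q_r$. We denote it by $S_r$ and its degree by $\mu$. It is a smooth quasi-projective scheme of relative dimension $2d$.

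Over $S_r$ we have the abelian schemes $\mathrm{Prym}=\ker(1+\iota^*)\subset J(\Sigma)$ and $A=J(\Sigma)/\pi^*J(X)$, both of relative dimension $d$. The map $\alpha=1-\iota^*:A\to\mathrm{Prym}$ and the projection $\beta:\mathrm{Prym}\to A$ compose to 2 in either order. By \cite{Mu}, $\deg\beta=2^{2g}$, and the principal polarisation $\Theta$ of $J(\Sigma)$ has $\Theta^d=2^gd!$ on the Prym variety. Hence on each fibre
\begin{equation}\label{eq:pol}
(\alpha^*\Theta)^d=2^{2d-g}\,d!.
\end{equation}
Every divisor of even degree on $\Sigma$ has a class in $A$. For $c\in\bz^n$ with even sum, let $s_c$ be the section of $A$ given by $\sum c_iP_i^+$.

\begin{lemma}\label{le:dict}
Over an algebraically closed field in which 6 and the $b_i$ are invertible, trivalent covers of type $(g,b)$ with level structure correspond to the points of $S_b$ where $s_b=0$ and there is a function $u$ on $\Sigma$ with
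\begin{equation}\label{eq:u}
\dv u=\sum b_i(P_i^+-P_i^-),\qquad d\log u=\eta.
\end{equation}
\end{lemma}
\begin{proof}
A function with this divisor can be scaled so that $u\cdot\iota^*u=1$, and then $u=h/\iota^*h$ by Hilbert's Theorem 90. Its value at a ramification point $w$ is $(-1)^{{\rm ord}_wh}$. The divisor $\dv h-\sum b_iP_i^+$ is $\iota$-invariant, so it is pulled back from $X$ exactly when all these orders are even. It follows that $s_b=0$ if and only if $u$ can be scaled to equal 1 at every ramification point.

Given a trivalent cover, put $q=df^2/f(f-1)$. It has leading coefficient $b_i^2$ at $P_i$, and its zeros are simple zeros at the points of index 3. Exactly one root of $u+1/u=2-4f$ satisfies (\ref{eq:u}), and it equals 1 at the ramification points of $\pi$.

Conversely, given such a $u$, put $f=(2-u-1/u)/4$. Away from its zeros and poles, $u$ is ramified only at the ramification points of $\pi$, with index 3. So $f$ is a trivalent cover. Both constructions respect isomorphisms.
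\end{proof}

Let $E\subset H$ be the anti-invariant parts of $H^0(\omega_\Sigma)\subset H^1_{dR}(\Sigma)$. They are bundles of ranks $d$ and $2d$ on $S_r$. As $\eta$ has constant residues, its Gauss-Manin derivative lies in $H$. The next lemma is the algebraic form of period coordinates.

\begin{lemma}\label{le:period}
The map $\nabla\eta:TS_r\to H$ is an isomorphism.
\end{lemma}
\begin{proof}
A variation $\dot q\in H^0(\omega_X^2(D))$ on a fixed curve maps to $\dot q/2\eta$, and this is an isomorphism onto $E$. Modulo $E$, the derivative of $\eta$ is its contraction with the Kodaira-Spencer class. This gives the map $H^1(T_X(-D))\to H^1(\co_\Sigma)^-$ induced by the isomorphism $\eta:T_X(-D)\to(\pi_*\co_\Sigma)^-$.
\end{proof}

\section{Logarithmic differentials}\label{sec:log}
Let $k=\overline{\mathbb F}_p$ with $p\geq5$, and let $r\in(\fp^\times)^n$. For a family $X$ of nodal curves, write $F$ for the absolute Frobenius of the base, $X'=F^*X$, and $\Fr:X\to X'$ for the relative Frobenius. Anything pulled back by $F$ carries a canonical connection. The Cartier operator is the $\co_{X'}$-linear surjection $\Fr_*\omega_X\to\omega_{X'}$ that sends $z^jdz/z$ to $z'^{j/p}dz'/z'$ if $p\mid j$, and to 0 otherwise. By the projection formula it takes sections of $\omega_X(D)^{p+1}$ to sections of $\omega_{X'}(D')^2$, which explains (\ref{eq:log}).

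We use two standard facts about smooth families \cite{Ka1,Ka2}. First, $\Car$ induces a horizontal map from $H^1_{dR}(X)$ to $F^*H^0(\omega_X)$, and likewise with logarithmic poles. Second, a connection $d+\eta$ on a line bundle has zero $p$-curvature exactly when $\Car\eta=F^*\eta$. In that case its horizontal sections form a line bundle on $X'$ whose pull-back is the given bundle. This is Cartier descent.

The map $H^1_{dR}(X)\to F^*H^0(\omega_X)$ is surjective, even for nodal curves, where de Rham cohomology is computed by $\co_X\to\omega_X$. Indeed, on each fibre the obstruction lies in $H^2$ of the complex $\co_X\to\ker\Car$, and this group vanishes because the cokernel of the complex is supported at the nodes.

\begin{proof}[Proof of Theorem~\ref{th:strebel}]
Both sides of (\ref{eq:log}) have leading coefficient $r_i^2$ at $P_i$. In local affine coordinates $x_1,...,x_d$ on the fibres of $\mathcal Q_r$, it therefore consists of $d$ equations $x_j^p=\Phi_j(x)$ with $\deg\Phi_j\leq(p+1)/2<p$. The quotient ring is free on the monomials with all exponents less than $p$.
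\end{proof}

On $S_r$ the form $\kappa=F^*\eta-\Car\eta$ has no residues, so it is a section of $F^*E$. Its zero scheme $Y=Y_r$ is the preimage of $\mathcal Y_r$, because $F^*q-\Car(q^{(p+1)/2})=F^*\eta\cdot\kappa$. By Lemma~\ref{le:period} the derivative
\begin{equation}\label{eq:dk}
\nabla\kappa=-\Car\circ\nabla\eta
\end{equation}
is surjective. So $Y$ is smooth of pure dimension $d$.

A section $\xi$ of $F^*A$ over $Y$ has a derivative $\nabla\xi:TY\to\mathrm{Lie}\,F^*A$. It is additive in $\xi$ and vanishes for sections of the form $F^*s$. At a zero of $\xi$ it is the usual derivative.

\begin{lemma}\label{le:xi}
For each $b\equiv r$ there is a section $\xi_b$ of $F^*A$ over $Y$ such that
\begin{enumerate}
\item its zeros are the trivalent covers of type $(g,b)$ with level structure;
\item $p\,\xi_b=F^*s_b$ and $\xi_{b+pc}=\xi_b+F^*s_c$;
\item $\nabla\xi_b$ is an isomorphism at every point of $Y$.
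\end{enumerate}
\end{lemma}
\begin{proof}
The connection $d+\eta$ on $\ell_b=\co(\sum b_i(P_i^+-P_i^-))=\alpha(s_b)$ is regular. Over $Y$ it descends to a line bundle $\ell'_b$ on $\Sigma'$. Descent respects tensor products and $\iota$. So $\ell'_b$ is a section of $F^*\mathrm{Prym}$, with $p\ell_b'=F^*\ell_b$ and $\ell'_{b+pc}=\ell'_b+F^*\ell_c$. Put
\[\xi_b=F^*s_b-\tfrac{p-1}{2}\beta(\ell'_b).\]
Then (2) holds and $\alpha(\xi_b)=\ell'_b$. Thus $\xi_b$ vanishes at a point exactly when $s_b$ and $\ell'_b$ do. Now $\ell'_b$ is trivial exactly when $\ell_b$ has a horizontal generator $1/u$, which is (\ref{eq:u}). Since (\ref{eq:u}) implies $\kappa=0$, Lemma~\ref{le:dict} gives (1).

For (3), let $v:\mathrm{Spec}\,k[\epsilon]\to Y$ be a tangent vector with $\nabla_v\xi_b=0$. Then $\ell'_b$ is constant on the constant family $\Sigma'_v$. A constant rational section of it pulls back to a horizontal rational section $1/u$ of $\ell_b$, so the relative form $d\log u$ equals $\eta$. Locally $1/u$ is a generator of $\ell_b$ multiplied by a $p$-th power. Hence the {\em absolute} form $d\log u$ is a closed lift of $\eta$, regular apart from logarithmic poles along the $P_i^\pm$. This means that $\nabla_v\eta=0$, so $v=0$ by Lemma~\ref{le:period}.
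\end{proof}

\section{Zeros of sections}\label{sec:zeros}
In this section $k$ is any algebraically closed field. Let $A\to U$ be a projective abelian scheme of relative dimension $d$, over a smooth irreducible quasi-projective variety of dimension $m\geq d$. Fix a projective closure $\overline U$, with hyperplane class $B$, such that $\overline U-U$ is the support of an effective Cartier divisor $\partial$.

Let $L$ be the cube of a symmetric, relatively very ample line bundle, and let $e=L^d$ on a fibre. After twisting $L$ by a line bundle from $U$, choose finite dimensional spaces $W'\subset W\subset H^0(A,L)$ such that on each fibre $W$ restricts onto all sections, and $W'$ onto those vanishing at the origin. We consider integer combinations $\sigma$ of finitely many fixed sections of $A$. Write $\|\sigma\|$ for 2 plus the largest absolute value of a coefficient. Constants $C$ do not depend on $\sigma$.

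A {\em free class} is the pull-back of $\co(1)$ under a rational map from $U$ to projective space, taken on any normal projective model where the map is a morphism. A product of free classes is represented by an effective cycle whose components meet any prescribed dense open set. The systems $\sigma^*W$ and $\sigma^*W'$ define free classes $M_\sigma$ and, if $\sigma\neq0$, $M'_\sigma$. Their difference is an effective divisor $G_\sigma$, which over $U$ is the pull-back of the zero scheme of $\sigma$.

\subsection{Heights.}
Let $K\supset k$ be a complete valued field with $|k^\times|=1$. For $y\in U(K)$ let $\delta(y)\leq1$ be the absolute value of a local equation of $\partial$ at the centre of $y$. Let $Z$ be a subvariety, closed in the product of $U$ with some projective spaces. Fix a standard affine chart of the ambient product of projective spaces, and regular functions $\phi_j$ without common zero on the part of $Z$ in this chart. The Nullstellensatz on the closure of $Z$ gives
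\begin{equation}\label{eq:null}
\delta(y)^C\leq\max_j|\phi_j(z)|\leq\delta(y)^{-C}
\end{equation}
whenever $z\in Z(K)$ lies over $y$ and has integral coordinates in the chart.

Now let $\Gamma$ be a complete curve with a rational map to $Z$, and sum the logarithm of (\ref{eq:null}) over its places. This shows that each line bundle on $Z$ has a height on $\Gamma$, well defined and additive up to $O(B\cdot\Gamma)$. The height is at least $-O(B\cdot\Gamma)$ if the bundle is relatively globally generated over $U$. The theorem of the cube and Tate's limit then give the familiar estimate \cite{Si}
\begin{equation}\label{eq:tate}
|M_\sigma\cdot\Gamma-\hat h_\Gamma(\sigma)|\leq C\,B\cdot\Gamma
\end{equation}
for curves meeting $U$. Here the N\'eron-Tate height $\hat h_\Gamma$ is a non-negative quadratic form. In particular
\begin{equation}\label{eq:size}
M'_\sigma\cdot\Gamma\leq M_\sigma\cdot\Gamma\leq C\|\sigma\|^2B\cdot\Gamma,
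\end{equation}
where the first inequality requires $\Gamma\not\subset G_\sigma$. The limit in the next lemma is an instance of the adelic intersection numbers of \cite{YZ}.

\begin{lemma}\label{le:poly}
For a closed $d$-dimensional subvariety $Y\subset U$, the limit $I_Y(\sigma)=\lim_{t\to\infty}t^{-2d}M_{t\sigma}^d\cdot\overline Y$ is a homogeneous polynomial of degree $2d$ in $\sigma$, and
\[|M_\sigma^d\cdot\overline Y-I_Y(\sigma)|\leq C\|\sigma\|^{2d-2}B^d\cdot\overline Y\]
with $C$ independent of $Y$. If $A\to U$ and the fixed data are defined over a number field, one constant serves for almost all of their reductions.
\end{lemma}
\begin{proof}
Consider $t^{-2d}M_{t\sigma_1}\cdots M_{t\sigma_d}\cdot\overline Y$. By (\ref{eq:tate}), replacing one factor $t^{-2}M_{t\sigma_j}$ by $s^{-2}M_{s\sigma_j}$ changes the product by at most $C(t^{-2}+s^{-2})$ times the product with $B$ in that place. Bound the latter by (\ref{eq:size}), and replace the factors one at a time. This proves convergence, and $s=1$ gives the estimate. By (\ref{eq:tate}) again, the limit is a quadratic form in each $\sigma_j$. The constants come from finitely many polynomial identities, which survive reduction at almost all primes.
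\end{proof}

\begin{lemma}\label{le:curve}
Let $\gamma$ be a fixed product of $m-d$ free classes. For $\sigma\neq0$,
\[\gamma\cdot M_\sigma'^{\,d-1}\cdot(eG_\sigma-M_\sigma)=o(\|\sigma\|^{2d}).\]
\end{lemma}
\begin{proof}
Let $U^*\subset U\times W'^{\,d-1}$ be the open set of $(y,w)$ for which $w$ cuts out a smooth curve in $A_y$. These curves are connected and contain the origin. They form a family $\mathcal C\to U^*$, of genus $g_0$ say.

Since $L$ is a cube, its sections vanishing at 0 and at a second point $a\in A_y$ have base scheme $\{0,a\}$ and embed the complement. By Bertini's theorem, the general curve through $a$ is smooth. So $U^*$ is dense in the irreducible variety of pairs $(y,w)$ with $\sigma(y)\neq0$ and $w(\sigma(y))=0$. Choosing $w$ generally, we can therefore represent $\gamma\cdot M_\sigma'^{\,d-1}$ by an effective 1-cycle $\Gamma$ whose components map rationally to $\mathcal C$ by $y\mapsto(y,w,\sigma(y))$. As $w$ is constant, heights on $U^*$ are $O(B\cdot\Gamma)$.

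On $\mathcal C$, the bundles $L$ and $L'=L(-[0])$ are generated by $W$ and $W'$, and $L^{e-1}\otimes L'^{-e}$ has fibre degree zero. Thus $L^{2g_0}\otimes(L^{e-1}\otimes L'^{-e})^{\pm j}$ is relatively globally generated for each $j>0$. Taking heights gives
\[|(eG_\sigma-M_\sigma)\cdot\Gamma|\leq\frac{2g_0}{j}M_\sigma\cdot\Gamma+C_j\,B\cdot\Gamma.\]
By (\ref{eq:size}), $M_\sigma\cdot\Gamma=O(\|\sigma\|^{2d})$ and $B\cdot\Gamma=O(\|\sigma\|^{2d-2})$. The lemma follows because $j$ is arbitrary.
\end{proof}

\subsection{The boundary.}
Suppose now that $k$ has characteristic $p$, that $m=d$, and that $A$, $L$, $W$ and $W'$ are pulled back by $F$. Fix a section $\xi$ for which $\nabla\xi$ is everywhere an isomorphism. If $\nabla\sigma=\nabla\xi$ then $\sigma$ has finitely many zeros, all reduced. Write $G_\sigma=G^0_\sigma+G^\partial_\sigma$, where $G^0_\sigma$ lies over these zeros and $G^\partial_\sigma$ lies over $\partial$.

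\begin{lemma}\label{le:bdy}
If $\nabla\sigma=\nabla\xi$ then $G^\partial_\sigma\leq C\log\|\sigma\|\cdot\partial$.
\end{lemma}
\begin{proof}
Let $K$ be the completion of $k(U)$ along a component of $G_\sigma^\partial$. Let $y\in U(K)$ be the tautological point, so $\delta=\delta(y)<1$. Call a formal germ with parameters $x_1,...,x_d$ {\em $j$-bounded} if, in a standard affine chart, the coefficient of $x^I$ in each coordinate has absolute value at most $\delta^{-j|I|}$.

By (\ref{eq:null}), some Jacobian minor of the equations of $U$ has absolute value at least $\delta^C$ at $y$. The implicit function theorem then gives a $C$-bounded parametrisation $y(x)$ of $U$ near $y$, in which $d$ of the coordinates are $y_i+x_i$.

A fixed morphism between projective $U$-schemes takes $j$-bounded germs over $y$ to $(j+C)$-bounded germs. Indeed, it is given by finitely many tuples of polynomials, and by (\ref{eq:null}) we can use a tuple whose denominator has absolute value at least $\delta^C$ at $x=0$. By repeated doubling, $\sigma$ is obtained from the fixed sections by $O(\log\|\sigma\|)$ additions and subtractions. Hence $\sigma(y(x))$ is $j$-bounded for an integer $j\leq C\log\|\sigma\|$.

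Take a basis of $W$ containing a basis of $W'$, and let $w$ be its largest member at $\sigma(y)$. For each $d$-tuple $\phi$ of the functions $w'/w$, with $w'$ in the basis of $W'$, consider the determinant of $d_{A/U}\phi\circ\nabla\xi$. These determinants and the functions $w'/w$ have no common zero, and they do not involve $\sigma$. Since $\phi$ is horizontal and $\nabla\sigma=\nabla\xi$, the value of the determinant along $\sigma$ is the Jacobian of $\phi\circ\sigma$.

Suppose that all $|w'/w|$ are less than $\delta^{C'j}$ at $\sigma(y)$, where $C'$ is a large constant. By (\ref{eq:null}), for some $\phi$ the Jacobian of $\phi(\sigma(y(x)))$ at $x=0$ has absolute value at least $\delta^C$. Rescale $x$ by an element of absolute value $\delta^{j+2}$. The series become integral and convergent on the unit polydisc, with Jacobian at least $\delta^{C+d(j+2)}$. For $C'$ large, Hensel's lemma gives a non-degenerate zero $y'$ of $\phi\circ\sigma$ within distance $\delta^2$ of $y$. Then $\delta(y')=\delta$, so $y'\in U(K)$. But a non-degenerate zero of equations over $k$ is a $k$-point, which forces $\delta(y')=1$. This contradiction proves the bound.
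\end{proof}

\begin{lemma}\label{le:count}
If $\nabla\sigma=\nabla\xi$ then $\sigma$ has $I_U(\sigma)/e+o(\|\sigma\|^{2d})$ zeros.
\end{lemma}
\begin{proof}
We drop the subscript $\sigma$, and take a model which over $U$ is the blow-up of the zeros. On each exceptional divisor $M$ is trivial and $M'$ is $\co(1)$, so the number of zeros is $G^0\cdot M'^{\,d-1}$. By Lemma~\ref{le:bdy} and (\ref{eq:size}),
\[G^\partial\cdot M^iM'^{\,d-1-i}=O(\|\sigma\|^{2d-2}\log\|\sigma\|).\]
Hence, up to $o(\|\sigma\|^{2d})$, the number of zeros is $G\cdot M'^{\,d-1}$, and so is $M\cdot M'^{\,d-1}/e$ by Lemma~\ref{le:curve}. The difference
\[M^d-M\cdot M'^{\,d-1}=\sum_{i=1}^{d-1}G^\partial\cdot M^iM'^{\,d-1-i}\]
is also negligible. Now apply Lemma~\ref{le:poly}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose $L$ on the abelian scheme $A$ of Section~\ref{sec:back} and pull it back by $F$. By Lemma~\ref{le:xi}, the sections $\xi_b$ with $b\equiv r$ all have the same invertible derivative. They lie in a finitely generated group, with $\|\xi_b\|=O(|b|)$. Apply Lemma~\ref{le:count} on each component of $Y_r$.

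The coordinates of $F^*s$ are the $p$-th powers of those of $s$, so $M_{F^*s}=pM_s$. Since $p\,\xi_b=F^*s_b$, we get $I_{Y_r}(\xi_b)=p^{-d}I_{Y_r}(s_b)$. Covers which are not trivalent are negligible, so the theorem holds with
\begin{equation}\label{eq:Vp}
V^{p,r}_{g,n}(b)=\frac{I_{Y_r}(s_b)}{\mu\,e\,p^d}.
\end{equation}
Finally, for $t\in\fp^\times$ the map $\eta\mapsto t\eta$ identifies $Y_r$ with $Y_{tr}$ and preserves the sections $s_c$.
\end{proof}

\section{Good and bad reduction}\label{sec:red}

\subsection{Large primes.}
Fix $b$ and let $S=S_b$ over $\overline{\mathbb Q}$. Choose the data of Section~\ref{sec:zeros} on $S$ and put $M_t=M_{ts_b}$. Intersection numbers are summed over the components of $S$.

Let $\overline S$ be a smooth projective compactification with normal crossing boundary $\partial$. The level structure gives $\Sigma$ stable reduction. After blowing up inside $\partial$, we may assume that $(\Sigma,P_i^\pm,\iota)$ extends to a stable curve \cite{dJO}, so that $E$ and $H$ extend. Let $E^+$ be the bundle of anti-invariant forms with at most simple poles at the $P_i^\pm$ and with residues at the $P_i^+$ proportional to $b$. The residue gives
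\[0\to E\to E^+\to\co\to0.\]
After blowing up further, $\eta$ spans a subbundle $\co(-\Delta)\subset E^+$, where $\Delta\geq0$ is supported on $\partial$. We then call $\overline S$ {\em good}. The quotient $R=E^+/\co(-\Delta)$ has rank $d$ and is compatible with pull-back between good compactifications. It satisfies
\[c_d(R)=\sum_ic_i(E)\Delta^{d-i}=c_d(E(\Delta)).\]
All of this is defined over a number field, so it can be reduced at places over large primes $p$. The reduction of $S$ contains $Y=Y_r$, where $r=b\bmod p$.

\begin{lemma}\label{le:limit}
Let $\gamma$ be a product of $d$ divisor classes on a good $\overline S$. As $p\to\infty$,
\[\gamma\cdot\overline Y=p^d\,\gamma\cdot c_d(R)+O(p^{d-1}).\]
\end{lemma}
\begin{proof}
Locally $\eta=\eta_0/z$, where $z$ is an equation of $\Delta$ and $\eta_0$ is a nowhere vanishing section of $E^+$. Since $z^p\kappa=F^*\eta_0-z^{p-1}\Car\eta_0$, the form $\kappa$ extends to a section of $F^*(E(\Delta))$ with no zeros on $\Delta$. Take a normal projective model of the reduction of $\overline S$ on which the zero scheme of $\kappa$ becomes a Cartier divisor $G$. Write $G=G_1+G_2$, where $G_1$ consists of the components that map into $\overline Y$.

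We claim that $G_2\leq C\partial$ with $C$ independent of $p$. The inverse of $\nabla\eta$ has poles along $\partial$ of order at most some $a\geq1$ independent of $p$. The map $\Car:H\to F^*E$ is surjective on all of $\overline S$. So by (\ref{eq:dk}), away from $\Delta$ the Jacobian matrix of $\kappa$ has local right inverses with poles of order at most $a$. If $v$ is the valuation of a component of $G$, some maximal minor therefore has valuation at most $da\,v(\partial)$. Suppose that $v(G)>2da\,v(\partial)$. Hensel's lemma gives a zero of $\kappa$, over the completed valuation ring, which agrees with the tautological point to order greater than $v(\partial)$. Its generic point lies in $S$, hence in $Y$. So the centre of $v$ lies in $\overline Y$, which proves the claim.

Put $R'=F^*(E(\Delta))/\co(G)$, so that $p^dc_d(R)=c_{d-1}(R')\cdot G$. The push-forward of $c_{d-1}(R')\cdot G_1$ is a $d$-dimensional class on $\overline Y$. It restricts to $[Y]$ over $S$, where $\kappa$ is transverse to zero \cite[\S14.1]{Ful}, and so it equals $[\overline Y]$. It remains to bound $\gamma\cdot c_{d-1}(R')\cdot G_2$.

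Choose an ample $B'$ such that $E(\Delta)^\vee(B')$ is globally generated. Then $N=B'-G/p$ is nef, and
\[c_{d-1}(R')=p^{d-1}\sum_{i<d}c_i(E(\Delta))(N-B')^{d-1-i}.\]
On a fixed blow-up of $\overline S$, chosen in characteristic zero, $E$ is filtered by line bundles. There $\gamma$, $B'$ and the Chern classes are polynomials in ample classes. We may assume that our model dominates the reduction of this blow-up. The number to be bounded is then $p^{d-1}$ times a fixed combination of products of $G_2$, a power of $N$, and fixed nef classes. Each product is non-negative. It does not decrease if we replace $G_2$ by $C\partial$, then $\partial$ by a multiple of $B'$, and then each $N$ by $B'$. The result is independent of $p$.
\end{proof}

The limiting class $c_d(R)$ detects the complex lattice points.

\begin{lemma}\label{le:zero}
Over $\overline{\mathbb Q}$, $\ \liminf_{t\to\infty}t^{-2d}M_t^d\cdot c_d(R)\geq\mu\,e\,V_{g,n}(b)$.
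\end{lemma}
\begin{proof}
The Hodge bundle of a family of stable curves in characteristic zero is nef \cite{Fuj}. Hence $E$, $E^+$ and $R$ are nef. Cone classes in a nef bundle have non-negative degree \cite[\S8.2]{La}. So $c_d(R)$ is non-negative on every $d$-dimensional projective variety over $\overline S$, and is at least the number of isolated zeros of any section of $R$ there.

On the zero locus of $ts_b$ in $S$ there is a function $u$ with divisor $t\sum b_i(P_i^+-P_i^-)$, unique up to scalars. Thus $d\log u$ defines a section of $R$ on this locus, which vanishes where $d\log u=t\eta$. By Lemma~\ref{le:dict}, after rescaling $q$, its zeros are the trivalent covers of type $(g,tb)$ with level structure. There are $\mu V_{g,n}(b)t^{2d}+O(t^{2d-1})$ of them.

Let $T$ be the union of the components of the locus $ts_b=0$ that contain one of these points. Each has dimension at least $d$, and $d$ further equations cut it down to a non-empty finite set, so it has dimension exactly $d$. The section $d\log u$ extends to the normalisation of $\overline T$. Indeed, over a discrete valuation ring, $u$ is a constant times a unit at each generic point of the special fibre. Therefore
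\[c_d(R)\cdot\overline T\geq\mu V_{g,n}(b)t^{2d}-O(t^{2d-1}).\]

Discard the components of $S$ that miss $T$, and take $\sigma=ts_b$ in Section~\ref{sec:zeros}. Over the generic points of $T$, the exceptional divisor of the blow-up of $\{\sigma=0\}$ is a $\bp^{d-1}$-bundle on whose fibres $M'$ is $\co(1)$. So $G\cdot M'^{\,d-1}$ pushes forward to $[\overline T]$ plus an effective class. The class $M^d-M\cdot M'^{\,d-1}$ is also effective. On a fixed blow-up, $c_d(R)$ is a combination of products of free classes, so Lemma~\ref{le:curve} applies to it. We obtain
\[e\,c_d(R)\cdot\overline T\leq c_d(R)\cdot M\cdot M'^{\,d-1}+o(t^{2d})\leq c_d(R)\cdot M^d+o(t^{2d}).\qedhere\]
\end{proof}

\subsection{Double zeros.}
Now fix $p$. Among the $p^d$ logarithmic differentials on the generic pointed curve, let $\nu$ be the number with simple zeros, counted with multiplicity.

\begin{lemma}\label{le:upper}
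We have $\rho_p(b)\leq\nu/p^d$. Equality holds if $d=1$ and no differential in the closure of the image of $Y$ in $\mathcal Y_r$ is a square on a component containing some $P_i$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be a smooth complete curve with a rational map to $Y$. After a finite base change $X$ has a stable model over $\Gamma$, and $q$ extends to it by Theorem~\ref{th:strebel}. The double cover is \'etale along the $P_i$. So $\Sigma$ has a regular model on which the $P_i^\pm$ are disjoint sections of self-intersection $-\psi_i\cdot\Gamma$.

Put $Z=\sum b_i(P_i^+-P_i^-)$, and choose a vertical $\mathbb Q$-divisor $\Phi$ such that $Z+\Phi$ is orthogonal to all components of fibres. By \cite{Hr}, the N\'eron-Tate height of $Z$ with respect to $\Theta$ is
\[-\tfrac12(Z+\Phi)^2=-\tfrac12Z^2+\tfrac12\Phi^2\leq-\tfrac12Z^2=\Psi\cdot\Gamma.\]
Under the extra hypothesis, $P_i^+$ and $P_i^-$ meet the same component of every fibre. Then $\Phi=0$ and equality holds.

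Take $L$ in the class $l\,\alpha^*\Theta$ for some integer $l$, and a closure $\overline Y$ mapping to the coarse space of $\mbar$. By (\ref{eq:tate}), $t^{-2}M_{ts_b}\cdot\Gamma\leq(l\Psi+Ct^{-2}B)\cdot\Gamma$. The class on the right is ample because $\Psi$ is nef. Replacing one factor at a time and letting $t\to\infty$ gives
\[I_Y(s_b)\leq l^d\,\Psi^d\cdot\overline Y=l^d\mu\nu\int_{\mbar}\Psi^d.\]
By (\ref{eq:pol}), $e=l^d2^{2d-g}d!$. Now compare (\ref{eq:Vp}) with (\ref{eq:vol}).
\end{proof}

\begin{lemma}\label{le:double}
A double zero at a smooth point of $X$ persists in every deformation inside $\mathcal Y_r$. Moreover $\nu\leq p^d-\left(\frac{p-1}2\right)^{d-1}$.
\end{lemma}
\begin{proof}
Over a complete local ring of $\mathcal Y_r$, Weierstrass preparation gives $q=(z^2-\epsilon)h(z)^2dz^2$ with $h$ a unit and $\epsilon$ in the maximal ideal. Evaluating (\ref{eq:log}) at $z'=0$ shows that the coefficient of $z^{p-1}$ in $h(z)(z^2-\epsilon)^{(p+1)/2}$ is $-h(0)^p\epsilon^p$. This coefficient is congruent to $-\frac{p+1}2h(0)\epsilon$ modulo $\epsilon^2$. So $\epsilon=0$.

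Now take a stable curve with $d$ nodes, so that each component is a line with three special points. The leading coefficients $x_j$ of $q$ at the nodes are coordinates on the fibre of $\mathcal Q_r$, and (\ref{eq:log}) becomes
\begin{equation}\label{eq:node}
x_j^p=x_j^{(p+1)/2}.
\end{equation}
The non-zero roots are simple, and they are the $(p-1)/2$ squares in $\fp^\times$. On a component with non-zero leading coefficients $a_1^2,a_2^2,a_3^2$, the differential has a double zero exactly when $a_1\pm a_2\pm a_3=0$.

If $(g,n)\neq(1,1)$, pick a node joining two different components. For any choice of non-zero roots at the other $d-1$ nodes, some non-zero root at this node produces a double zero. If $(g,n)=(1,1)$, take $x_1=r_1^2/4$. At each of the resulting points $\mathcal Y_r\to\mbar$ is \'etale, and the whole sheet through the point has a double zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:density}]
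Lemmas~\ref{le:upper} and \ref{le:double} give the upper bound, since $(p-1)/2p\geq2/5$.

For the limit, Lemma~\ref{le:poly} gives
\[I_Y(s_b)\geq t^{-2d}M_t^d\cdot\overline Y-Ct^{-2}B^d\cdot\overline Y\]
for all large $p$, with $C$ independent of $t$ and $p$. Fix $t$, and choose a good $\overline S$ on which the maps defining $B$ and $M_t$ are morphisms. By (\ref{eq:Vp}) and Lemma~\ref{le:limit},
\[\mu\,e\,V_{g,n}(b)\liminf_{p\to\infty}\rho_p(b)\geq t^{-2d}M_t^d\cdot c_d(R)-Ct^{-2}B^d\cdot c_d(R).\]
The number $B^d\cdot c_d(R)$ does not depend on $t$. Letting $t\to\infty$ and using Lemma~\ref{le:zero}, we get $\liminf\rho_p(b)\geq1$.
\end{proof}

\section{Examples}\label{sec:ex}
When $d=1$, Lemma~\ref{le:upper} can give the density exactly.

Let $(g,n)=(1,1)$. On $y^2=(x-e_1)(x-e_2)(x-e_3)$ the differentials in $\mathcal Q_r$ are $r_1^2(x-c)dx^2/4y^2$. They have simple zeros unless $c$ is one of the $e_j$, and these three values form an irreducible cover of $\modm_{1,1}$. By Lemma~\ref{le:double} this cover contains the sheet of $\mathcal Y_r$ through the simple root $r_1^2/4$ of (\ref{eq:node}). It is therefore a component of $\mathcal Y_r$ of multiplicity one, and $\nu=p-3$. By the residue theorem, $q$ is a square only at that root, which is not in the closure of $Y$. Hence for every $p\geq5$
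\[N^p_{1,1}(b)\sim\Big(1-\frac3p\Big)\frac{b^2}{48}\qquad(b\text{ even},\ p\nmid b).\]
Zapponi's enumeration \cite[Theorem 5.1]{Za} gives the same proportion $3/p$ of bad reduction for Lam\'e curves of large prime order.

Let $(g,n)=(0,4)$, and assume that $r_i\neq\pm r_j$ for $i\neq j$ and that $r_1\pm r_2\pm r_3\pm r_4\neq0$. On a smooth curve the numerator of $q$ moves in a pencil of binary quartics, whose discriminant has degree 6. No member is a square, by the second assumption. A member with a multiple zero has a rational spectral curve and residues in $\fp$, so it is logarithmic.

By the first assumption at most two zeros can collide near the boundary of $\modm_{0,4}$. So on the generic curve each such member has a single double zero. The parameter $\epsilon$ of Lemma~\ref{le:double} has non-zero derivative along the pencil. Thus each is a simple root both of the discriminant and of (\ref{eq:log}), and $\nu=p-6$. On a nodal curve, $q$ is a square on a component only at the simple roots $(r_i\pm r_j)^2$ of (\ref{eq:node}). These are not in the closure of $Y$, by Lemma~\ref{le:double}. Hence
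\[N^p_{0,4}(b)\sim\Big(1-\frac6p\Big)\frac{b_1^2+b_2^2+b_3^2+b_4^2}{4}\qquad(b\equiv r\bmod p).\]

\end{document}
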